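# Almost sure KPZ relations for flow lines and CLE gaskets of the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aru computed the *expected* quantum Minkowski dimension of an SLE$_\kappa$ flow line of a Gaussian free field (GFF), measured by the Liouville measure of the same field. We prove that his formula gives the almost sure quantum Hausdorff and Minkowski dimensions. We also prove that, multiplied by $d_\gamma$, it gives the Hausdorff dimension in the Liouville quantum gravity (LQG) metric, as conjectured by Gwynne and Pfeffer. We determine the full spectrum of thick points on the curve, and extend the Hausdorff dimension results to every segment of every SLE$_\kappa(\underline\rho)$ flow, level or counterflow line with $\kappa<8$. We solve the same problems for the CLE$_\kappa$ gasket, $4<\kappa<8$, where the KPZ relation is explicit but not quadratic.

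## 1. Introduction

### 1.1 Setting

The GFF $h$ has covariance $-\log|z-w|+O(1)$ and circle averages $h_r(z)$. Its set of $\alpha$-thick points is
$$\mathcal T_\alpha=\{z:\ h_r(z)/\log(1/r)\to\alpha\text{ as }r\to0\}.$$
Fix $\gamma\in(0,2)$ and put $Q=2/\gamma+\gamma/2$. Let $\mu$ be the Liouville measure of $h$ [DS] and $D_h$ its LQG metric [GM]. Let $d_\gamma$ be the dimension of this metric, and $\xi=\gamma/d_\gamma$.

We write $\dim$ and $\dim_D$ for Hausdorff dimension in the Euclidean metric and in $D_h$. The quantum Hausdorff dimension $\dim_\mu$ of [RV1] is defined in the same way from the sums $\sum_i\mu(\mathbb B_i)^u$ over covers by small Euclidean balls $\mathbb B_i$.

Let $0<\kappa<8$ and $\chi=2/\sqrt\kappa-\sqrt\kappa/2$. Let $\eta$ be a chordal SLE$_\kappa(\underline\rho)$ in $\mathbb H$, with Loewner maps $g_t$, driving function $W_t$ and finitely many boundary force points $V_t^j$. Set
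$$\mathfrak h_t(z)=\text{const}-\frac2{\sqrt\kappa}\arg(g_t(z)-W_t)-\sum_j\frac{\rho_j}{\sqrt\kappa}\arg(g_t(z)-V^j_t)-\chi\arg g_t'(z),\tag{1}$$
frozen when $z$ is swallowed.

We use the standard coupling of $\eta$ with a GFF $h$ of mean $\mathfrak h_0$ [Du, SS, S2, MS1, WW]. Given $\eta$ up to a stopping time $\tau$ before the continuation threshold, $h$ is $\mathfrak h_\tau$ plus independent zero-boundary GFFs in the components of $\mathbb H\setminus\eta[0,\tau]$. The curve is continuous and is determined by $h$.

We study two random sets $X$.

* **Case F**, $0<\kappa<8$. There are no force points, and $X$ is the range of $\eta$.
* **Case G**, $4<\kappa<8$. There is one force point, of weight $\kappa-6$, at $0^-$. The curves of $h$ aimed at interior points form the CLE$_\kappa$ exploration tree, and they are determined by $h$ [S1, MS4]. The set $X$ is the gasket, that is, the set of points surrounded by no loop.

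As in [A], we move to the unit disc by a Möbius map $\Phi:\mathbb D\to\mathbb H$, replacing $h$ by $h\circ\Phi-\chi\arg\Phi'$. The mean $\mathfrak h_0$ is then bounded. We regard $X$ as a relatively closed subset of $\mathbb D$.

### 1.2 Previous results

For sets independent of $h$, the KPZ relation was proved by Duplantier–Sheffield [DS] and Rhodes–Vargas [RV1] for the measure, and by Gwynne–Pfeffer [GP] for the metric. The thick points of such sets are treated in [HMP, GHM].

In Case F, Aru [A] proved that the expected quantum Minkowski dimension of $X$ is the root $q\in(0,1)$ of
$$1+\frac\kappa8=\Big(2+\frac{\gamma^2}2\Big)q-\frac{\gamma^2}2\Big(1-\frac\kappa4\Big)^2q^2.\tag{2}$$
He deduced the almost sure upper bound $\dim_\mu X\le q$. He asked for an almost sure version of (2), for its extension to all flow and counterflow lines, and for the corresponding relation for the CLE gasket [A, §7].

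Gwynne and Pfeffer [GP, §1.3] proved worst-case inequalities between $\dim$ and $\dim_D$ for arbitrary sets, and conjectured that $\dim_DX=d_\gamma q$ in Case F. The Euclidean dimension of $X$ is due to [RS, Be] in Case F and to [SSW, MSW] in Case G.

### 1.3 New results

In Case F let $\Psi=\Psi_F$, where
$$\Psi_F(a)=\frac\kappa8-1+\frac12\Big(1-\frac\kappa4\Big)^2a^2 .$$
In Case G put $p=1-4/\kappa$ and
$$\Psi(a)=\frac\kappa8\,(p^2+y^2-x^2),\qquad\text{where}\quad y=\frac{2pa}{\sqrt\kappa\,x},\quad \cot\pi x=\cot(\pi p)\tanh\pi y,\quad p<x<1-p.\tag{3}$$
In §3 we show that (3) determines $x$ uniquely. We also show that in both cases $\Psi$ is smooth and convex, and that
$$-1<\Psi_F(a)\le\Psi(a)<a^2/2.\tag{4}$$
Hence, for $-\Psi(0)<d\le2$, there is a unique $q(d)\in(0,1)$ with
$$d+\Psi(\gamma q(d))=(2+\gamma^2/2)\,q(d).\tag{5}$$
Put $q=q(2)$. In Case F this is the root of (2). Finally, let
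$$f(\alpha)=2+\inf_{a\in\mathbb R}\big(\Psi(a)-a\alpha\big).$$

**Theorem 1.** *In Cases F and G the following hold.*

**(a)** *Almost surely, $\dim_DX=d_\gamma q$ and $\dim_\mu X=q$.*

**(b)** *Let $\Sigma_n(u)=\sum\mu(S)^u$, where the sum is over dyadic squares of side $2^{-n}$ meeting $X$. Almost surely, $\Sigma_n(u)\to\infty$ for $0<u<q$ and $\Sigma_n(u)\to0$ for $u>q$.*

**(c)** *For each $\alpha$, almost surely $\dim(X\cap\mathcal T_\alpha)=f(\alpha)$ if $f(\alpha)\ge0$, and $X\cap\mathcal T_\alpha=\emptyset$ if $f(\alpha)<0$. Here $\dim\emptyset=0$.*

**(d)** *If $A\subset\mathbb D$ is a deterministic Borel set with $\dim A>-\Psi(0)$, then the essential supremum of $\dim_D(X\cap A)$ is $d_\gamma\,q(\dim A)$.*

In Case F with $\kappa\ne4$, the spectrum is
$$f(\alpha)=1+\frac\kappa8-\frac{\alpha^2}{2(1-\kappa/4)^2}.$$
For $\kappa=4$ we have $f(0)=3/2$, and $f=-\infty$ elsewhere.

In Case G, $2\Psi(a)/a^2$ tends to $1$ as $a\to+\infty$ and to $(1-\kappa/4)^2$ as $a\to-\infty$. So $\Psi$ is not quadratic.

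Replacing $h$ by $-h$, which is the convention of [MS1] for $\kappa>4$, replaces $\Psi(a)$ by $\Psi(-a)$ in all statements and proofs. This matters only in Case G.

**Theorem 2.** *Let $0<\kappa<8$, and let $\eta$ be any chordal SLE$_\kappa(\underline\rho)$ in $\mathbb H$ coupled with $h$ by (1). Then (a) and (c) hold for $X=\eta[t_1,t_2]\cap\mathbb H$, with the $q$ and $f$ of Case F, simultaneously for all $0\le t_1<t_2$ before the continuation threshold.*

The main new tool is the two-point estimate of §4. The usual obstacle is that the curve can travel back and forth between two points. We avoid it by bounding the covariation of the two one-point martingales by the Dirichlet Green function. This also gives short proofs of the lower bounds of [Be] and [MSW], which we do not use.

Some ingredients are borrowed. The angle diffusion is used as in [Be, SSW, A]. Truncating a second moment by a barrier is standard for multiplicative chaos [Ber]. The passage from thick points to metric dimension follows [GP].

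Constants $C,c$ may depend on the parameters and on a fixed compact set, but never on points or scales.

## 2. The exploration

We collect the standard facts that we need. A *target* is any point of $\mathbb D$ in Case F. In Case G it is a point of a fixed countable set containing all the lattice points used below. For the exploration tree see [S1] and [MSW, §2], and for its coupling with $h$ see [MS4].

**(E1)** For a target $z$, let $U_s^z$ be the unexplored component containing $z$, parametrized by its conformal radius:
$$\operatorname{crad}(z,U_s^z)=(1-|z|^2)e^{-s},\qquad 0\le s\le\zeta^z.$$
In Case F, the time $\zeta^z$ is reached when $z$ is swallowed or the curve ends. In Case G, it is reached when the branch to $z$ first closes a counterclockwise loop around $z$. For $z\notin X$, the final domain is the component of $\mathbb D\setminus X$ containing $z$. By Koebe's theorem,
$$\tfrac14(1-|z|^2)e^{-\zeta^z}\le\operatorname{dist}(z,X\cup\partial\mathbb D)\le e^{-\zeta^z}.\tag{6}$$

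**(E2)** Given the exploration up to time $s$, on $\{s<\zeta^z\}$ the field in $U^z_s$ is a zero-boundary GFF plus a harmonic function $\mathfrak h^z_s$. If $w\in U_s^z$ is a target, then $(U_s^z,\mathfrak h_s^z)=(U_{s'}^w,\mathfrak h_{s'}^w)$ for some $s'<\zeta^w$. Moreover,
$$|\mathfrak h_s^z(w)-\mathfrak h^z_s(z)|\le C\quad\text{whenever }|w-z|\le\operatorname{crad}(z,U_s^z)/8.\tag{7}$$

**(E3)** The process $B_s^z=\mathfrak h_s^z(z)-\mathfrak h_0(z)$ is a standard Brownian motion up to $\zeta^z$. We continue it independently afterwards. Let $\theta_s^z/\pi$ be the harmonic measure from $z$ of the boundary arc to the left of the tip. This arc ends at the terminal point of the curve in Case F, and at the force point in Case G. Then
$$d\theta_s=-\frac{\sqrt\kappa}2\,dB_s+\frac{\kappa-4}4\cot\theta_s\,ds.\tag{8}$$
In Case F, $\theta_0^z\in(0,\pi)$ is continuous in $z$, and $\zeta^z$ is the hitting time of the *killing set* $\{0,\pi\}$. In Case G, $\theta_0^z=0$, the process reflects instantaneously at $0$, and the killing set is $\{\pi\}$.

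**(E4)** The explorations towards two targets $z\ne w$ can be run in one filtration, with continuous clocks $S_t^z\uparrow\zeta^z$ and $S^w_t\uparrow\zeta^w$. In this filtration $B^z_{S^z_t}$ and $B^w_{S^w_t}$ are local martingales. While both points are being explored in a common domain $U_t$, their cross-variation has differential $-dG_{U_t}(z,w)\ge0$, where $G$ is the Green function. Afterwards it is constant.

We recall the computation behind these facts. In half-plane coordinates, let $\sqrt\kappa\,\widetilde B$ be the martingale part of $W$, and put $P_t(z)=\operatorname{Im}\frac2{g_t(z)-W_t}<0$. We have $\theta=\arg(g_t(z)-W_t)-\arg(g_t(z)-V_t)$, with the last term omitted in Case F. The Loewner equation and Itô's formula give
$$d\mathfrak h_t(z)=P_t(z)\,d\widetilde B_t,\qquad ds=P_t(z)^2dt,\qquad -dG_t(z,w)=P_t(z)P_t(w)\,dt,$$
$$d\theta=-\tfrac{\sqrt\kappa}2P_t(z)\,d\widetilde B_t+\tfrac{\kappa-4}4\cot\theta\;P_t(z)^2dt .$$
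In Case G, each branch is a concatenation of such chordal pieces. Two branches agree until their targets are separated, and are conditionally independent afterwards. Finally, (7) follows from (1): the last term is controlled by Koebe distortion, and the other non-constant terms are bounded.

## 3. One-point estimates

Put $m=8/\kappa-1>0$, and let $\Delta(\theta)$ be the distance from $\theta$ to the killing set. By (8), the drift of $e^{aB_s}\psi(\theta_s)$ is $e^{aB_s}\mathcal L_a\psi(\theta_s)$, where
$$\mathcal L_a\psi=\frac\kappa8\Big[\psi''+2(p\cot\theta+b)\psi'+b^2\psi\Big],\qquad p=1-\frac4\kappa,\quad b=-\frac{2a}{\sqrt\kappa}.$$
Note that $m=1-2p$.

**Lemma 3.** *The function $\Psi$ is well defined and smooth, and it satisfies (4). For each $a$ there is a solution $\varphi=\varphi_a$ of $\mathcal L_a\varphi=\Psi(a)\varphi$ which is smooth and positive on $[0,\pi]$ minus the killing set. It satisfies $\varphi\asymp\Delta^m$, and $\Delta|\varphi'/\varphi|\to m$ as $\Delta\to0$. In Case G, $\varphi'(0)=0$.*

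*Proof.* In Case F, substitution shows that
$$\varphi(\theta)=(\sin\theta)^m\exp\big(\tfrac12m\sqrt\kappa\,a\theta\big)$$
works, and (4) is immediate.

In Case G we have $0<p<\frac12$ and $0<m<1$. For $\Lambda\ge0$ consider the equation
$$\psi''+2(p\cot\theta+b)\psi'+\Lambda\psi=0.\tag{9}$$
It has regular singular points at $\pi\mathbb Z$, with exponents $0$ and $m$. Let $\psi_1=1+O(\theta^2)$ and $\psi_2=\theta^m(1+O(\theta))$ be the Frobenius solutions at $0$. The function $\psi_1$ is jointly continuous in $\theta\in[0,\pi]$ and $\Lambda$.

We find $\psi_1(\pi)$ by computing in two ways the trace of the shift $\psi\mapsto\psi(\cdot+\pi)$, acting on the solutions of (9) in $\{\operatorname{Im}\theta>0\}$.

First, after continuation through this half-plane, $\psi_1$ and $e^{-i\pi m}\psi_2$ are real on $(-\pi,0)$. So there are real numbers $c_1,\dots,c_4$ with
$$\psi_1(\cdot+\pi)=c_1\psi_1+c_2e^{-i\pi m}\psi_2,\qquad \psi_2(\cdot+\pi)=c_3\psi_1+c_4e^{-i\pi m}\psi_2 .$$
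Letting $\theta\uparrow0$ gives $c_1=\psi_1(\pi)$. The trace is therefore $\psi_1(\pi)-c_4e^{2\pi ip}$.

Second, in the variable $e^{2i\theta}$, equation (9) has a regular singular point at the origin, where $\cot\theta=-i$. The shift is the monodromy around this point. The indicial equation gives the behaviours $e^{i(p+ib\pm\omega)\theta}$, where $\omega^2=(p+ib)^2+\Lambda$. Hence the trace equals $2e^{i\pi p-\pi b}\cos\pi\omega$.

Multiply both expressions by $e^{-2\pi ip}$ and take imaginary parts. This gives
$$\psi_1(\pi)=-\frac{2e^{-\pi b}}{\sin2\pi p}\operatorname{Im}\big(e^{-i\pi p}\cos\pi\omega\big).$$
Write $\omega=x-iy$ with $x\ge p$. Then $y=-pb/x$, as in (3), and $\Lambda=x^2-y^2-p^2+b^2$ increases from $0$ as $x$ increases from $p$. For $x\in[p,1-p]$ the last formula becomes
$$\psi_1(\pi)=\frac{e^{-\pi b}\sin\pi x\cosh\pi y}{\cos\pi p}\,J(x),\qquad J(x)=\cot\pi x-\cot(\pi p)\tanh\pi y .$$
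We have $J(p)>0>J(1-p)$ and
$$J'(x)=-\frac\pi{\sin^2\pi x}+\frac{\pi y\cot\pi p}{x\cosh^2\pi y}.$$
This is negative if $y\le0$. At a zero of $J$ with $y>0$, the second term equals
$$\frac{\cot\pi x}x\cdot\frac{\pi y}{\sinh\pi y\cosh\pi y}<\frac{\cot\pi x}{x}<\frac\pi{\sin^2\pi x}.$$
So $J'<0$ at every zero. The zero is therefore unique, and it depends smoothly on $a$. Let $\Lambda_*$ be the corresponding value of $\Lambda$.

For $\Lambda=0$ we have $\psi_1\equiv1$. Consider the first $\Lambda$ for which $\min_{[0,\pi]}\psi_1=0$. An interior zero would be a double zero, which is impossible for a nontrivial solution of (9). So the only zero is at $\pi$, and this $\Lambda$ is $\Lambda_*$.

Take $\varphi=\psi_1$ at $\Lambda=\Lambda_*$. Near $\pi$ it is $(\pi-\theta)^m$ times a non-vanishing analytic function. Its eigenvalue for $\mathcal L_a$ is
$$\tfrac\kappa8(b^2-\Lambda_*)=\tfrac\kappa8(p^2+y^2-x^2).$$
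For fixed $a$, the right side is decreasing in $x$. It equals $a^2/2$ at $x=p$ and $\Psi_F(a)$ at $x=1-p$. This proves (4). ∎

**Lemma 4.** *The process*
$$M_s^z=e^{aB^z_s-\Psi(a)s}\varphi_a(\theta^z_s)\mathbf 1_{s<\zeta^z}$$
*is a continuous martingale. For every $\varepsilon>0$, uniformly in $z$ and $s$,*
$$\mathbb E\big[e^{aB_s^z};\,s<\zeta^z\big]\le Ce^{(\Psi(a)+\varepsilon)s}.\tag{10}$$
*The function $\Psi$ is convex.*

*Proof.* By Itô's formula, $M$ is a continuous local martingale. On bounded time intervals it is dominated by a multiple of $\sup e^{aB}$, so it is a martingale.

Choose $\lambda\in(0,1)$ with $\lambda m<2$. Then
$$\mathcal L_a\varphi^\lambda=\varphi^\lambda\Big[\lambda\Psi(a)+(1-\lambda)\frac{a^2}2-\frac\kappa8\lambda(1-\lambda)\Big(\frac{\varphi'}\varphi\Big)^2\Big],$$
which tends to $-\infty$ at the killing set. Thus $(\mathcal L_a-\Psi(a)-\varepsilon)(1+\varphi^\lambda)$ is negative near that set and bounded elsewhere.

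It follows that for small $c>0$ the function $\widetilde\varphi=\varphi+c(1+\varphi^\lambda)$ satisfies $(\mathcal L_a-\Psi(a)-\varepsilon)\widetilde\varphi\le0$. So $e^{aB_s-(\Psi(a)+\varepsilon)s}\widetilde\varphi(\theta_s)\mathbf 1_{s<\zeta}$ is a supermartingale. Since $\widetilde\varphi$ is bounded above and away from zero, (10) follows.

As $\varphi$ is bounded, the identity $\mathbb EM_s=\varphi(\theta_0)$ gives a matching lower bound. Hence $\Psi(a)=\lim_{s\to\infty} s^{-1}\log\mathbb E[e^{aB_s};s<\zeta]$, which is convex in $a$. ∎

Since $\Psi(0)<0$, (10) also shows that $\zeta^z<\infty$ almost surely for each fixed $z$. We will use that
$$dM_s=M_s\,\beta(\theta_s)\,dB_s,\qquad \beta=a-\frac{\sqrt\kappa}2\frac{\varphi'}\varphi,\qquad|\beta|\le C\varphi^{-1/m}.\tag{11}$$

## 4. The two-point estimate

Fix $a\in\mathbb R$, $\delta\in(0,\frac14)$ and a compact set $K\subset\mathbb D$. Put
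$$\alpha=\Psi'(a),\qquad I=a\alpha-\Psi(a).$$
By convexity, $I=2-f(\alpha)\ge-\Psi(0)>0$.

Given $c_*>0$, an integer $k_0$ and a sequence $\varepsilon_k\to0$, define
$$\tau^z=\inf\{s:\varphi(\theta_s^z)\le c_*e^{-m\delta s}\},$$
$$E_n(z)=\{\tau^z>n\}\cap\{|B_k^z-\alpha k|\le\varepsilon_kk\text{ for all integers }k\in[k_0,n]\},$$
and $Y_n(z)=M_n^z\mathbf 1_{E_n(z)}$. Note that $\tau^z<\zeta^z$ almost surely.

**Proposition 5.** *One can choose $c_*$, $k_0$ and $\varepsilon_k\to0$ so that, for all integers $n\ge k_0$ and all targets $z,w\in K$,*
$$\mathbb EY_n(z)\ge c,\qquad\mathbb E[Y_n(z)Y_n(w)]\le C\,(|z-w|\vee e^{-n})^{-(I+\delta)/(1-4\delta)}.$$

*Proof.* **First moment.** We have $\mathbb EM^z_n=\varphi(\theta_0^z)\ge c_0>0$ on $K$. By optional stopping, the Markov property of $B$, and (10),
$$\begin{aligned}\mathbb E[M_n;\tau^z\le n]&=\mathbb E[M_{\tau^z};\tau^z\le n]\\&\le c_*\sum_{k\ge0}e^{-m\delta k}\,\mathbb E\Big[\mathbf 1_{k<\zeta}\sup_{k\le s\le k+1}e^{aB_s-\Psi(a)s}\Big]\le Cc_*\sum_{k\ge 0}e^{-m\delta k/2}.\end{aligned}$$
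Choose $c_*$ so that this is at most $c_0/4$.

Next, $\Psi(a\pm\lambda)-\Psi(a)\mp\lambda\alpha=o(\lambda)$. Given $\varepsilon>0$, take $\lambda>0$ small and apply (10) at $a\pm\lambda$:
$$\mathbb E[M_k;|B_k-\alpha k|>\varepsilon k]\le C\sum_\pm e^{-(\Psi(a)\pm\lambda\alpha+\lambda\varepsilon)k}\,\mathbb E[e^{(a\pm\lambda)B_k};k<\zeta]\le Ce^{-\lambda\varepsilon k/2}.$$
This is summable in $k$ for each $\varepsilon$, uniformly in $z$. A diagonal choice gives $\varepsilon_k\to0$ and $k_0$ such that $|a|\varepsilon_k\le\delta$ for $k\ge k_0$ and
$$\sum_{k\ge k_0}\mathbb E[M_k;|B_k-\alpha k|>\varepsilon_kk]\le c_0/4.$$
Since $M$ is a martingale, it follows that $\mathbb EY_n(z)\ge c_0/2$. Our choices also give
$$M_k^z\le C_1e^{(I+\delta)k}\quad\text{on }E_n(z),\text{ for integers }k_0\le k\le n.\tag{12}$$

**A bound on the Green function.** Let $U$ be simply connected and write $G=G_U(z,w)$. Under a conformal map $\mathbb D\to U$ sending $0$ to $z$, the preimage of $w$ has modulus $e^{-G}$. Koebe's growth theorem gives $|z-w|\le\operatorname{crad}(z,U)/(4\sinh^2(G/2))$. Hence
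$$G_U(z,w)\le\big(\operatorname{crad}(z,U)/|z-w|\big)^{1/2}.\tag{13}$$

**Second moment.** Let $j$ be the least integer $j\ge k_0$ with $e^{-(1-4\delta)j}\le|z-w|$, and let $j=\infty$ if $z=w$. It suffices to prove
$$\mathbb E[Y_n(z)Y_n(w)]\le Ce^{(I+\delta)(j\wedge n)}.$$
If $j\ge n$, this follows from (12) and $\mathbb EM_n^w\le C$. So assume $j<n$.

Work in the filtration of (E4), and put $N_t^z=M^z_{S_t^z\wedge n}$ and $N_t^w=M^w_{S_t^w\wedge n}$. These are nonnegative local martingales. Let $\tau$ be the first time at which $S_t^z\wedge n\ge\tau^z$ or $S_t^w\wedge n\ge\tau^w$. For $j\le k\le n$ let
$$T_k=\inf\{t:\max(S_t^z,S_t^w)\ge k\},$$
and put $T_{n+1}=\infty$ and $T=T_j$.

On $[T_k,T_{k+1}\wedge\tau)$ both stopped clocks are at most $k+1$, and neither barrier has been hit. By (11),
$$|\beta(\theta^z)\beta(\theta^w)|\le Ce^{2\delta k}$$
on this interval. At time $T_k$ one of the two conformal radii is at most $e^{-k}$. By (E4), (13) and the symmetry of $G$, the total increase of the cross-variation of $B^z$ and $B^w$ after $T_k$ is at most $(e^{-k}/|z-w|)^{1/2}$.

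Let $\Gamma_t$ be the cross-variation of $\log N^z$ and $\log N^w$ accumulated over $[T,t]$. The last two bounds give, for $T\le t<\tau$,
$$|\Gamma_t|\le C\sum_{k\ge j}e^{2\delta k}e^{-k/2}|z-w|^{-1/2}\le C\big(e^{-(1-4\delta)j}/|z-w|\big)^{1/2}\le C.$$
By Itô's formula, $N_t^zN_t^we^{-\Gamma_t}$, started at $T$ and stopped at $\tau$, is a nonnegative local martingale. Fatou's lemma therefore gives, on $\{T<\tau\}$,
$$\mathbb E\big[N_\infty^zN_\infty^w\mathbf 1_{\tau=\infty}\mid\mathcal F_T\big]\le CN_T^zN_T^w.$$

On $E_n(z)\cap E_n(w)$ we have $T<\tau=\infty$, and one of the two clocks equals $j$ at time $T$. By (12), the $\mathcal F_T$-measurable event
$$\Omega_T=\{T<\tau,\ \min(N_T^z,N_T^w)\le C_1e^{(I+\delta)j}\}$$
then occurs. Consequently
$$\mathbb E[Y_n(z)Y_n(w)]\le C\,\mathbb E[N_T^zN_T^w;\Omega_T]\le Ce^{(I+\delta)j}\,\mathbb E[N_T^z+N_T^w]\le Ce^{(I+\delta)j}.\qquad∎$$

## 5. Thick points

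We use a standard modulus of continuity. For compact $K$ and fixed $L>1$, almost surely for all small $r$,
$$|h_{r_1}(z_1)-h_{r_2}(z_2)|\le(\log 1/r)^{2/3}\quad\text{if }z_i\in K,\ |z_1-z_2|\le Lr,\ r_i\in[r/L,Lr].\tag{14}$$
Indeed, the variance of this increment is at most $C(|z_1-z_2|+|r_1-r_2|)/r$ [HMP, §2]. By the Dudley and Borell–TIS inequalities, the oscillation over each of $O(r^{-2})$ cells has uniformly Gaussian tails. Borel–Cantelli along $r=e^{-n}$ gives (14).

Thick points are unchanged when a continuous function is added to the field. They are also almost surely preserved by a fixed conformal map $\phi$, as in [HMP]. To see this, note that the Gaussian variables $(h\circ\phi)_r(z)-h_r(\phi(z))$ have locally uniformly bounded means and variances. The same union bound and (14) show that they are $o(\log1/r)$, locally uniformly.

The next lemma is analogous to the comparison made for nested CLE$_4$ in [APP].

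**Lemma 6.** *Let $K\subset\mathbb D$ be compact. Almost surely, for all large $s$ and all targets $z\in K$ with $\zeta^z>s$,*
$$|h_{e^{-s}}(z)-B_s^z|\le s^{3/4}.$$

*Proof.* Fix a large integer $k_1=k_1(K)$. Consider the $O(e^{2k})$ points $w\in e^{-k-k_1}\mathbb Z^2$ in a compact neighbourhood of $K$, and put $r_w=(1-|w|^2)e^{-(k-3)}/8$.

By (E2), on $\{\zeta^w>k-3\}$ the variable $h_{r_w}(w)-\mathfrak h_0(w)-B_{k-3}^w$ is conditionally centred Gaussian with variance $\log8$. The oscillation of $B^w$ on $[k-3,k+3]$ also has Gaussian tails. By Borel–Cantelli, almost surely both are at most $k^{2/3}$ in absolute value, for all large $k$ and all such $w$.

Now let $\zeta^z>s$ and $k=\lfloor s\rfloor$, and let $w$ be a lattice point nearest to $z$. If $k_1$ is large enough, then $|z-w|\le\operatorname{crad}(z,U_s^z)/400$. By (E2), $U_s^z=U^w_{s'}$ for some $s'<\zeta^w$, and Koebe's theorem gives $|s'-s|\le2$. By (7), $|B_s^z-B_{s'}^w|\le C$. Combining these bounds with (14) proves the lemma. ∎

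**Proposition 7.** *Let $A\subset\mathbb D$ be a deterministic Borel set, $\alpha=\Psi'(a)$ and $I=a\alpha-\Psi(a)$. If $0<u<\dim A-I$, then with positive probability $\dim(X\cap A\cap\mathcal T_\alpha)\ge u$.*

*Proof.* Choose $\delta$ so that $u'=u+(I+\delta)/(1-4\delta)<\dim A$. By Frostman's lemma, some compact subset of $A$ carries a probability measure $\nu$ of finite $u'$-energy. Let $K\subset\mathbb D$ be a compact neighbourhood of its support. Let $[z]_n$ be a point of $e^{-n}\mathbb Z^2$ nearest to $z$, and for large $n$ set
$$\nu_n(dz)=Y_n([z]_n)\,\nu(dz).$$

We have $|[z]_n-[w]_n|\vee e^{-n}\ge|z-w|/3$. By Proposition 5, the total mass of $\nu_n$ has mean at least $c$ and bounded second moment, and the $u$-energy of $\nu_n$ has bounded mean.

By the Paley–Zygmund and Markov inequalities, there is $L$ such that, with probability bounded below in $n$, the mass lies in $[1/L,L]$ and the energy is at most $L$. With positive probability this happens for infinitely many $n$. On that event, a subsequence converges weakly to a nonzero measure $\nu_\infty$ of finite $u$-energy, supported in $A$.

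Each $w\in\operatorname{supp}\nu_\infty$ is the limit, along a subsequence, of lattice points $z_n$ for which $E_n(z_n)$ holds. Since $\zeta^{z_n}>n$, (6) gives $w\in X$. By Lemma 6,
$$|h_{e^{-k}}(z_n)-\alpha k|\le\varepsilon_kk+k^{3/4}$$
for all $k\le n$ beyond a random threshold that does not depend on $n$. Letting $n\to\infty$ gives the same bound at $w$. By (14), $w\in\mathcal T_\alpha$. The energy criterion for Hausdorff dimension finishes the proof. ∎

### Proof of Theorem 1(c)

*Upper bound.* Fix a compact set $K$, and fix $a\in\mathbb R$ and $\varepsilon>0$. Let $w\in X\cap\mathcal T_\alpha\cap K$, and let $z=[w]_{n+k_1}$ with $k_1=k_1(K)$ large. By (6), (14) and Lemma 6, for all large $n$,
$$\zeta^z>n\quad\text{and}\quad|B_n^z-\alpha n|\le\varepsilon n.$$
By (10), the expected number of lattice points with these two properties is at most
$$C\exp\big(n[2+\Psi(a)-a\alpha+(|a|+1)\varepsilon]\big).$$
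If the bracket is nonnegative, it bounds $\dim(X\cap\mathcal T_\alpha\cap K)$ from above. If it is negative, the set is empty. Now optimize over $a$ and $\varepsilon$, and exhaust $\mathbb D$ by compact sets.

*Lower bound.* Suppose $f(\alpha)>0$. Then $\alpha=\Psi'(a)$ for some $a$. Indeed, for $\kappa\ne4$, the function $\Psi'$ is onto by convexity and (4). For $\kappa=4$, we must have $\alpha=0=\Psi'(0)$. Proposition 7 with $A=\mathbb D$ shows that, for each $u<f(\alpha)$, we have $\dim(X\cap\mathcal T_\alpha)\ge u$ with positive probability.

It remains to show that this dimension is deterministic. Map back to $\mathbb H$. There $X$ is determined by $h$, and the law of $(h,X)$ is invariant under dilations. So $\dim(X\cap\mathcal T_\alpha)$ is a function of $h$ which is almost surely invariant under $h\mapsto h(2\,\cdot)$. This transformation is mixing: $h$ is Gaussian, and the covariance of $h$ and $h(2^n\cdot)$, tested against functions compactly supported in $\mathbb H$, tends to $0$. Hence the dimension is almost surely constant. ∎

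**Remark.** In Case F, (1) gives $B_s^z=-\chi\arg g_t'(z)+O(1)$, and Lemma 6 applies to every point of the curve. Let $\kappa\neq4$. By (c), the set of points of the curve at which the winding rate $s^{-1}\arg g_t'(z)$ tends to $\lambda$ has dimension $1+\kappa/8-2\lambda^2/\kappa$ almost surely, whenever this number is nonnegative. For $\kappa<4$ this matches the parabola predicted by Duplantier and Binder [DB].

## 6. Quantum dimensions

### 6.1 Inputs on LQG

Both $\mu$ and $D_h$ are locally determined by $h$, and are covariant under $h\mapsto h\circ\phi+Q\log|\phi'|$ for conformal $\phi$. Adding a continuous function $v$ to $h$ multiplies the measure by $e^{\gamma v}$ and the length element by $e^{\xi v}$ (Weyl scaling) [DS, GM].

For the whole-plane GFF we use three moment bounds.

* The internal diameter of a closed disc within a larger open disc has finite moments of all orders below $4d_\gamma/\gamma^2$ [DFGPS, Theorem 1.8].
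* The distance across an annulus has all negative moments [DFGPS, Theorem 1.9].
* The mass of a disc has all negative moments [RV2, Theorem 2.12].

We need the following two consequences.

**(L1)** Consider a zero-boundary GFF in a simply connected domain $U$. Let $r=\operatorname{crad}(z,U)$, $\mathbb B=\mathbb B(z,r/16)$ and $0<a\le\gamma$. Then
$$\mathbb E\big[\mu(\mathbb B)^{a/\gamma}+(\operatorname{diam}_D\mathbb B)^{a/\xi}\big]\le Cr^{Qa},$$
where the diameter is internal to $\mathbb B(z,r/8)$, and $C$ does not depend on $U$.

For the measure, this follows from Jensen's inequality and the identity $\mathbb E\mu(dw)=\operatorname{crad}(w,U)^{\gamma^2/2}dw$.

For the metric, rescale so that $z=0$ and $r=4$, whence $\mathbb D\subset U$. In $\mathbb D$, both our field and the whole-plane field are a zero-boundary GFF plus an independent harmonic function. By Koebe's theorem, the variance of the harmonic function is locally bounded uniformly in $U$. So its supremum on $\frac12\mathbb D$ has uniformly Gaussian tails. Weyl scaling now transfers the moment bound, since $a/\xi\le d_\gamma<4d_\gamma/\gamma^2$.

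**(L2)** For compact $K$ and $\varepsilon>0$, almost surely for all small $r$ and all $z\in K$,
$$\min\big\{\mu(\mathbb B(z,r))^{1/\gamma},\ D_h(z,\partial\mathbb B(z,r))^{1/\xi}\big\}\ge r^{Q+\varepsilon}e^{h_r(z)}.$$

By locality and Weyl scaling, it suffices to treat the whole-plane field. Divide $\mu(\mathbb B(z,r/2))^{1/\gamma}$ and $D_h(\partial\mathbb B(z,r/4),\partial\mathbb B(z,r/2))^{1/\xi}$ by $r^Qe^{h_r(z)}$. The laws of the two ratios do not depend on $z$ or $r$, and they have all negative moments. A union bound over a grid of mesh $r/10$ along $r=e^{-n}$, together with (14), gives (L2).

### 6.2 Upper bounds in Theorem 1(a), (b), (d)

Fix $0<a\le\gamma$, $\varepsilon>0$ and $R\ge1$. Let $S$ be a dyadic square with side $\ell$ and centre $z$. Call $S$ *near* if $\operatorname{dist}(S,X)\le R\ell$. Put $r=16(R+1)\ell$.

Suppose first that $1-|z|^2>r$, and define $s$ by $(1-|z|^2)e^{-s}=r$. If $S$ is near, then $\zeta^z>s$ by (6). Condition on the exploration up to time $s$, and apply (E2), (L1) and (10):
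$$\begin{aligned}\mathbb E\big[\mu(S)^{a/\gamma}+(\operatorname{diam}_DS)^{a/\xi};\ S\text{ near}\big]&\le Cr^{Qa}\,\mathbb E[e^{aB_s^z};s<\zeta^z]\\&\le C\ell^{Qa-\Psi(a)-\varepsilon}(1-|z|^2)^{\Psi(a)+\varepsilon}.\end{aligned}\tag{15}$$
Since $\Psi(a)>-1$, the last factor sums to $O(\ell^{-2})$ over these squares.

There are $O(\ell^{-1})$ other squares meeting $\mathbb D$. They lie within $O(\ell)$ of $\partial\mathbb D$, so each has $\mathbb E\mu(S)\le C\ell^{\gamma Q}$. By Jensen's inequality, they contribute $O(\ell^{Qa-1})$ to the sum below. Using $\Psi(a)>-1$ again, we obtain
$$\mathbb E\sum_{S\text{ near}}\mu(S)^{a/\gamma}\le C\ell^{Qa-\Psi(a)-2-\varepsilon}.\tag{16}$$
The same bound holds for the sum of $(\operatorname{diam}_DS)^{a/\xi}$ over the near squares meeting a fixed compact set.

If $\gamma q<a\le\gamma$, then $Qa>2+\Psi(a)$ by convexity. So for small $\varepsilon$ these expectations are summable over $\ell=2^{-n}$, and both sums tend to $0$ almost surely. This gives $\dim_DX\le d_\gamma q$. It also gives $\Sigma_n(u)\to0$ for $q<u\le1$, and hence for all $u>q$. The ball circumscribed about a square meeting $X$ is covered by nine near squares, so $\dim_\mu X\le q$ as well.

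For (d), let $\gamma q(\dim A)<a\le\gamma$. Then $Qa-\Psi(a)-\varepsilon>\dim A$ for small $\varepsilon$. For compact $K$, the set $A\cap K$ therefore has deterministic covers by small dyadic squares with $\sum_i\ell_i^{Qa-\Psi(a)-\varepsilon}$ arbitrarily small. Keep only the squares meeting $X$ and apply (15). This shows that $X\cap A\cap K$ almost surely has zero $(a/\xi)$-dimensional Hausdorff measure for $D_h$.

### 6.3 Lower bounds in Theorem 1(a), (b), (d)

**Lemma 8.** *Almost surely, for all $\alpha<Q$ and all sets $Z\subset\mathcal T_\alpha$,*
$$\dim_DZ\ge\frac{\dim Z}{\xi(Q-\alpha)},\qquad\dim_\mu Z\ge\frac{\dim Z}{\gamma(Q-\alpha)}.$$
*Moreover, if $0<u<\dim Z/(\gamma(Q-\alpha))$, then the sum of $\mu(S)^u$ over dyadic squares of side $2^{-n}$ meeting $Z$ tends to $\infty$.*

*Proof.* Fix $\varepsilon>0$. Write $Z$ as a countable union of relatively compact sets $Z_N$ on which $h_r(z)\ge(\alpha-\varepsilon)\log(1/r)$ for all $r<1/N$.

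By (L2) and (14), every sufficiently small ball of radius $r$, or square of side $r$, that meets $Z_N$ has mass at least $r^{\gamma(Q-\alpha+3\varepsilon)}$. Likewise,
$$D_h(z,w)\ge|z-w|^{\xi(Q-\alpha+3\varepsilon)}$$
for all sufficiently close $z,w\in Z_N$.

Comparing covering sums gives all three assertions for $Z_N$, with $Q-\alpha+3\varepsilon$ in place of $Q-\alpha$. Now use $\dim Z=\sup_N\dim Z_N$ and let $\varepsilon\to0$. ∎

Let $-\Psi(0)<d\le2$, $a=\gamma q(d)$ and $\alpha=\Psi'(a)$. The convex function $a'\mapsto d+\Psi(a')-Qa'$ vanishes at $a$ and is negative at $\gamma>a$. Hence $\alpha<Q$. By (5),
$$d-I=d+\Psi(a)-a\alpha=a(Q-\alpha)>0.\tag{17}$$

For $d=2$, part (c) gives $\dim(X\cap\mathcal T_\alpha)=a(Q-\alpha)$ almost surely. Lemma 8, applied to $Z=X\cap\mathcal T_\alpha$, then gives
$$\dim_DX\ge a/\xi=d_\gamma q,\qquad\dim_\mu X\ge q,\qquad\Sigma_n(u)\to\infty\ \text{ for }0<u<q.$$

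For $d=\dim A$, combine Proposition 7, (17) and Lemma 8. They show that $\dim_D(X\cap A)$ exceeds any given number below $a/\xi=d_\gamma q(\dim A)$ with positive probability. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

**Step 1: initial segments without force points.** Work in $\mathbb H$, and suppose $f(\alpha)>0$. The quantity $\dim(\eta[0,t]\cap\mathcal T_\alpha)$ increases to $f(\alpha)$ as $t\to\infty$, by Theorem 1(c). By scaling, its law does not depend on $t>0$. So almost surely it equals $f(\alpha)$ for every $t>0$.

**Step 2: invariance.** Apply a fixed conformal map, and add a continuous, possibly random, function to the field. Thick points are preserved, $D_h$ changes in a locally bi-Lipschitz way, and $\mu$ changes by a locally bounded density. So the statements about $\mathcal T_\alpha$ and $\dim_D$ are preserved.

The bound $\dim_\mu\le q$ is preserved too. Indeed, on a compact set, the image of a small dyadic square lies in a ball whose preimage is covered by boundedly many nearby squares of the same size. Since (16) holds for every $R$, these balls give the required cover.

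**Step 3: pieces away from the force points.** Fix a rational $t>0$ and an integer $N$. Condition on $\eta[0,t]$, on the event that $t$ precedes the continuation threshold and $\min_j|W_t-V_t^j|>1/N$. Let $\tau_{t,N}$ be the first later time at which this minimum equals $1/N$, capped at $t+N$.

Mapping by $g_t-W_t$ gives a new curve and a new field, coupled by (1). Up to time $\tau_{t,N}$ the drift of the driving function is bounded. By Girsanov's theorem, the law of the new stopped curve is absolutely continuous with respect to that of a stopped SLE$_\kappa$.

Given this stopped curve, the field has the same conditional law as in the coupling without force points, plus a constant and the force-point terms of (1). These terms define a continuous function on $\mathbb H$. Indeed, no force point has been hit, so each argument $\arg(g(z)-V^j)$ tends to a constant ($0$ or $\pi$) at the new hull, and it equals that constant in the swallowed components.

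By Theorem 1 and Steps 1 and 2, the upper bounds in (a) and (c) therefore hold almost surely for $\eta[t,\tau_{t,N}]\cap g_t^{-1}(\mathbb H)$. Also, every nontrivial initial segment of this piece satisfies the lower bound in (c).

**Step 4: covering.** We have $g_t^{-1}(W_t)=\eta(t)$ and $g_t^{-1}(V_t^j)\in\mathbb R$. So $W$ meets no force point at a time $t_0$ with $\eta(t_0)\in\mathbb H$. By continuity, there is $N$ such that $t_0\in(t,\tau_{t,N})$ for all rational $t<t_0$ close enough to $t_0$.

If $t_0$ is the first visit to the point $\eta(t_0)$, then this point also lies in $g_t^{-1}(\mathbb H)$. Thus the countably many pieces of Step 3 cover the part of the curve in $\mathbb H$. This proves the upper bounds.

Half-plane capacity increases strictly, so every interval $(t_1,t_2)$ contains a rational $t$ with $\eta(t)\in\mathbb H$. Hence $\eta[t_1,t_2]$ contains an initial segment of one of the pieces, and the lower bound in (c) follows. Lemma 8 is a local statement, so it holds in $\mathbb H$. Together with (17), it gives the lower bounds in (a). ∎
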